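\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\def\zz{\mathbb{Z}}\def\ee{\mathbb{E}}\def\pp{\mathbb{P}}\def\e{\mathrm{e}}
\def\mfa{\mathfrak{a}}\def\cL{\mathcal{L}}\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cG{\mathcal{G}}
\def\osc{\operatorname{osc}}\def\Var{\operatorname{Var}}

\title{\bf Optimal tail estimates for exclusion processes\\ without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine both tail exponents of the stationary height function for a class of one-dimensional exclusion processes that need not be integrable, attractive or translation invariant. On the scale $t^{1/3}$, the upper tail has exponent $\frac32$ and the lower tail has exponent $3$. We prove upper and lower bounds of matching order, from typical fluctuations up to large deviations. The class consists of the finite range lattice gases that allow nearest neighbor jumps in the direction of the drift, preserve the Bernoulli measures, and have a flux proportional to $\rho(1-\rho)$. It contains exclusion processes with non-nearest neighbor jumps, in any doubly stochastic environment and with any symmetric speed change. No parameter is assumed to be small.

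The main tool is a weighted energy estimate. It shows that the cumulant generating functions of the height field are comparable to those of the TASEP, uniformly in time. For the lower tail we apply it with a weight built from disjoint last passage paths.
\end{abstract}

\section{Introduction}

In the Kardar--Parisi--Zhang (KPZ) class, the height at time $t$ fluctuates on the scale $t^{1/3}$, and its two tails are very different. An upward deviation of size $ut^{1/3}$ should have probability $\e^{-\Theta(u^{3/2})}$, and a downward one should have probability $\e^{-\Theta(u^3)}$. The first can be produced along a single space-time path. The second requires the whole of a two-dimensional region to behave atypically. These exponents should not depend on the microscopic rules.

Landon and Sosoe \cite{LS} obtained the exponent $\frac32$ for the upper tail of the stationary stochastic six vertex model and of the nearest neighbor asymmetric simple exclusion process (ASEP). For the lower tail they proved a bound with exponent $\frac32$, and asked whether it could be improved towards $3$. They also gave a broader motivation for tail estimates: such estimates may be accessible in models that are not exactly solvable.

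In this paper we address the two questions together. We prove two-sided bounds with exponents $\frac32$ and $3$ for a class of exclusion processes with fixed, non-integrable jump rates. A basic example is the process with an arbitrary finite range jump law $p(\cdot)$ that has positive mean and $p(1)>0$. To our knowledge, this is the first proof of the lower tail exponent $3$ for a particle system that is not exactly solvable.

\subsection{Earlier work on tail estimates}

\subsubsection{Integrable approaches}

Cubic lower tail bounds are known for geometric and exponential last passage percolation (LPP) \cite{BDMMZ,LR,BGHK}, for the KPZ equation \cite{CG} and for the $q$-pushTASEP \cite{CH}. The lower tail of the stochastic six vertex model with step data has been studied in the large \cite{DLM} and moderate \cite{GS} deviations regimes. Each of these works starts from an exact formula for the model at hand. The same is true of the limit theorems for the ASEP \cite{Agg,ACH}.

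\subsubsection{Probabilistic and geometric methods}

The coupling method of Bal\'azs and Sepp\"al\"ainen \cite{BS,BKS} gives the order of the variance. Together with the exponential identity used in \cite{EJS}, it also gives the upper tail exponent \cite{LS,LS2}. For particle systems it rests on microscopic concavity, a strong monotonicity property that is not known for general finite range exclusion processes. Geometric bootstrapping upgrades weak tail bounds to the cubic one in LPP \cite{GH} and in the O'Connell--Yor polymer \cite{LS3}. It requires a description of the model in terms of paths, which our models do not have.

\subsubsection{Comparison methods}

Sethuraman \cite{Set} showed that the resolvent norms of finite range exclusion processes with drift are equivalent. Quastel and Valk\'o \cite{QV1,QV2} deduced that the diffusivity is of order $t^{1/3}$ in the sense of Laplace transforms, and is at most of this order at fixed times. These results concern second moments. Quastel and Sarkar \cite{QS} compared transition probabilities with those of the totally asymmetric process (TASEP). This yields convergence to the KPZ fixed point in a regime that is perturbative around the TASEP; see \cite{DZ} for the precise scope. The underlying fact, due to Xu and Varadhan \cite{Xu,Var}, is that an exclusion generator without drift decomposes into cycles.

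We also start from a cycle decomposition. The new point is that it gives a comparison at the exponential scale, at fixed times, with no smallness assumption.

\section{Definitions and results}

\subsection{Definition of the model}

Configurations are elements $\eta\in\{0,1\}^\zz$, and $\nu_\rho$ is the Bernoulli product measure of density $\rho$. A particle jumps from $x$ to $y$ at rate $c_{x,y}(\eta)$, which vanishes unless $\eta_x=1$ and $\eta_y=0$. The generator is
\[
\cL f(\eta)=\sum_{x,y}c_{x,y}(\eta)\big(f(\eta^{x,y})-f(\eta)\big).
\]

\begin{ass}\label{ass}
There are an integer $r\ge1$ and $\mfa\in(0,1)$ such that:
\begin{enumerate}[label=\normalfont(\roman*)]
\item $c_{x,y}=0$ if $|x-y|>r$. The rate $c_{x,y}$ depends only on the sites in $[x-r,x+r]$ and is at most $\mfa^{-1}$. Moreover, $c_{x,x+1}(\eta)\ge\mfa\,\eta_x(1-\eta_{x+1})$.
\item $\nu_\rho$ is invariant for every $\rho\in(0,1)$.
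\item For every $\rho$, the mean current across each bond under $\nu_\rho$ is $\rho(1-\rho)$.
\end{enumerate}
\end{ass}

Any positive multiple of $\rho(1-\rho)$ is reduced to (iii) by rescaling time. Up to this normalization, the following are examples.
\begin{enumerate}[label=(\alph*)]
\item \emph{Finite range exclusion.} Take $c_{x,y}=p(y-x)\eta_x(1-\eta_y)$, where $p$ has finite support, $p(1)>0$ and $\sum_kkp(k)>0$.
\item \emph{Doubly stochastic environments.} Take $c_{x,y}=p(x,y)\eta_x(1-\eta_y)$ satisfying (i), with $\sum_yp(x,y)=\sum_yp(y,x)$ for all $x$. The drift $\sum_{x\le z<y}(p(x,y)-p(y,x))$ does not depend on $z$, and we require it to be positive. No periodicity or ergodicity of the environment is needed.
\item \emph{Speed change.} To either model, add exchanges of $\eta_x$ and $\eta_{x+1}$ at any bounded rates that depend on the other sites within a bounded distance. The resulting process is in general neither attractive nor of gradient type.
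\end{enumerate}
The TASEP is the case $c_{x,x+1}=\eta_x(1-\eta_{x+1})$ with no other jumps. We mark objects associated with it by a circle, as in $\cL^\circ$, $\pp^\circ_\rho$ and $\ee^\circ_\rho$.

A height function is a map $h:\zz\to\zz$ with $h(x)-h(x-1)=\eta_x$. When a particle crosses the bond $(x,x+1)$ to the right, $h(x)$ decreases by one, and when a particle crosses it to the left, $h(x)$ increases by one. We write $h_t$ for the height function at time $t$, normalized by $h_0(0)=0$, and $\pp_\rho$ for the law of the process started from $\nu_\rho$. Set
\begin{equation}\label{eqn:mg}
m(t,x):=\ee_\rho[h_t(x)]=\rho x-\rho(1-\rho)t,\qquad g(t,x):=-\frac{(t-x)^2}{4t},\qquad v:=1-2\rho .
\end{equation}
Here $g$ is the limit shape of the TASEP with step data and $v$ is the characteristic speed. They are related by
\begin{equation}\label{eqn:parabola}
m(t,x)=g(t,x)+\frac{(x-vt)^2}{4t}.
\end{equation}

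\subsection{Tail estimates}

Our main result is the following.

\begin{thm}\label{thm:main}
Let Assumption \ref{ass} hold, and let $\rho\in(0,1)$ and $A>0$. There are $c,C>0$, depending only on $r,\mfa,\rho,A$, such that for $|x-vt|\le At^{2/3}$ and $1\le u\le ct^{2/3}$,
\begin{align}
c\,\e^{-Cu^{3}}&\le\pp_\rho\big[h_t(x)-m(t,x)\le-ut^{1/3}\big]\le C\e^{-cu^{3}},\label{eqn:main-low}\\
c\,\e^{-Cu^{3/2}}&\le\pp_\rho\big[h_t(x)-m(t,x)\ge ut^{1/3}\big]\le C\e^{-cu^{3/2}}.\label{eqn:main-up}
\end{align}
\end{thm}

When $u$ is of order $t^{2/3}$, these are large deviation bounds with speeds $t^2$ and $t$. The upper bound for the lower tail holds in a stronger form, which is uniform in the density. For larger deviations it is uniform over all initial data.

\begin{thm}\label{thm:lower}
Let Assumption \ref{ass} hold and let $\theta\in(0,1)$. There are $c,C>0$, depending only on $r,\mfa,\theta$, such that the following holds for $t\ge1$ and $|x|\le(1-\theta)t$. For all $\rho\in(0,1)$ and $s\ge0$,
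\begin{equation}\label{eqn:lower}
\pp_\rho\big[h_t(x)\le g(t,x)-s\big]\le C\exp\big(-c\min\{s^3/t,\,s^2\}\big).
\end{equation}
If $Ct^{2/3}\le s\le t$, the same bound holds for the process started from any deterministic configuration.
\end{thm}

\subsection{Comparison with the TASEP}

For a finite linear combination $X=\sum_i\lambda_ih_{t_i}(x_i)$ of heights at arbitrary space-time points, define
\[
\Lambda(X):=\log\ee_\rho[\e^X],\qquad\Lambda^\circ(X):=\log\ee^\circ_\rho[\e^X].
\]

\begin{thm}\label{thm:compare}
Let Assumption \ref{ass} hold. There is $K_*\ge1$, depending only on $r$ and $\mfa$, such that for every $\rho\in(0,1)$ and every $X$ as above,
\begin{align}
K_*\,\Lambda(X/K_*)&\le\Lambda^\circ(X)\qquad\text{provided that }\textstyle\sum_i|\lambda_i|\le1,\label{eqn:comp-a}\\
K_*\,\Lambda^\circ(X/K_*)&\le\Lambda(X).\label{eqn:comp-b}
\end{align}
\end{thm}

The mean of $X$ is the same in the two models, so these inequalities also hold for the centered variables. They contain no error term. In particular, expanding to second order gives $K_*^{-1}\Var^\circ(X)\le\Var(X)\le K_*\Var^\circ(X)$ for every $X$.

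Our results have two limitations. The flux must be exactly parabolic, so neither general lattice gases nor the stochastic six vertex model are covered. Also, the factor $K_*$ prevents us from identifying the constants in the exponents.

\subsection{Methods and outline}

Let $f_s$ solve the forward equation of one process, and let $\varphi_s>0$ solve the backward equation of another. If the two processes were the same, $\int f_s\varphi_s$ would be constant. We show that if they only have the same flux, then
\[
\int f_s^2\,\varphi_s^{1/K}
\]
is non-increasing, for $K$ large and under a mild condition on $\varphi$. The convex power of $f$ produces a negative term that is quadratic in the gradient of $f$. The concave power of $\varphi$ produces one that is quadratic in the gradient of $\log\varphi$. The difference of the two generators is a sum of local cycles, so it contributes only a product of these two gradients, which can be absorbed. This is in the spirit of Davies' method for heat kernel bounds \cite{Dav}, with the weight taken from the solvable model.

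The condition on $\varphi$ is that a single jump changes $\log\varphi$ by a bounded amount. This is why \eqref{eqn:comp-a} is restricted to small $\lambda_i$. The restriction is harmless for the upper tail. However, a Chernoff bound for the lower tail at level $u$ needs a parameter of order $u^2t^{-1/3}$, which can be as large as $t$. We therefore use a different $\varphi$, namely the Laplace transform of the total weight of about $u^{3/2}$ disjoint last passage paths in the region that the interface has yet to cross. Each path carries a small part of the parameter, and a single jump affects only one path. Disjoint paths were used to study lower tails in LPP in \cite{BGHH,GH}.

From the literature we use only the following facts about solvable models: the upper tail of the stationary TASEP, the identification of exponential LPP with the Wishart ensemble and its bidiagonal model, and a lower bound for the lower tail of the largest Wishart eigenvalue. They are stated where they are needed.

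\subsection{Notation and organization}

The constants $c,C>0$ may change from line to line. A \emph{forward jump} is the jump of a particle to its right neighbor. We consider operators $Vf(\eta)=\sum_{\eta'}V(\eta,\eta')(f(\eta')-f(\eta))$ whose rates $V(\eta,\eta')$ may have either sign, and we write
\[
V^*1(\eta):=\sum_{\eta'}\big(V(\eta',\eta)-V(\eta,\eta')\big).
\]

Section \ref{sec:eq} contains the cycle decomposition. Section \ref{sec:energy} contains the weighted energy estimate and the proof of Theorem \ref{thm:compare}. In both, constants depend only on $r$ and $\mfa$. Theorem \ref{thm:lower} is proven in Section \ref{sec:lower} and Theorem \ref{thm:main} in Section \ref{sec:main}. A random matrix estimate is deferred to the appendix.

\section{Equilibrium properties of the generator}\label{sec:eq}

\subsection{Decomposition into cycles}

Let $I_x:=[x-r,x+r]$. Let $\cL_x$ and $\cL_x^\circ$ be the parts of $\cL$ and $\cL^\circ$ made of jumps that start at $x$. The next lemma is a version of the decomposition of \cite{Xu,Var} for inhomogeneous rates with speed change.

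\begin{lem}\label{lem:cycle}
For each $y$ there is an operator $G_y$ with signed rates bounded by $C$, which involves only forward jumps inside $[y+1-r,y+r]$ and depends only on these sites, such that
\[
V_x:=\cL_x-\cL_x^\circ-G_x+G_{x-1}
\]
satisfies $V_x^*1=0$ for all $x$.
\end{lem}

\begin{proof}
Let $d_x:=(\cL_x-\cL^\circ_x)^*1$. This is a bounded function of the sites in $I_x$. Since jumps conserve the number of particles, $\nu_\rho[(\cL_x-\cL_x^\circ)f]=\nu_\rho[d_xf]$ for all $\rho$ and all local $f$. Expand $d_x=\sum_{S\subset I_x}\hat d_x(S)\chi_S$, where $\chi_S=\prod_{z\in S}(2\eta_z-1)$. Then $\hat d_x(\emptyset)=0$. Since $\nu_{1/2}$ is invariant for both processes, $\sum_x\hat d_x(S)=0$ for every $S$. Define
\[
W_y:=\sum_{S\ne\emptyset}\Big(\sum_{x\le y}\hat d_x(S)\Big)\chi_S=-\sum_{S\ne\emptyset}\Big(\sum_{x>y}\hat d_x(S)\Big)\chi_S .
\]
Comparing the two expressions, we see that only sets $S\subset[y+1-r,y+r]$ contribute. Thus $W_y$ is a bounded function of these sites, and $W_y-W_{y-1}=d_y$.

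We claim that $\nu_\rho[W_y]=0$ for all $\rho$. Take $f=\sum_{|z-y|\le3r}(\eta_z-\rho)$. A jump starting at a site $x\le y$ changes $f$ exactly when it crosses the bond $(y-3r-1,y-3r)$, and every jump across this bond starts at such a site. The two processes have the same mean current, so
\[
0=\sum_{x\le y}\nu_\rho[(\cL_x-\cL_x^\circ)f]=\sum_{x\le y}\nu_\rho[d_xf]=\nu_\rho[W_yf]=\rho(1-\rho)\frac{\mathrm d}{\mathrm d\rho}\nu_\rho[W_y].
\]
In the third equality we telescoped, and used that $W_x$ is independent of the centered function $f$ when $x$ is far to the left. Since $\nu_{1/2}[W_y]=0$, the claim follows.

Hence $W_y$ sums to zero over the configurations of $[y+1-r,y+r]$ with any given number of particles. Forward jumps make each such set of configurations into a connected graph of bounded size. On a finite connected graph, a function with zero sum is the divergence of a signed flow, which can be constructed on a spanning tree. This gives $G_y$ with bounded rates and $G_y^*1=W_y$. Finally, $V_x^*1=d_x-W_x+W_{x-1}=0$.
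\end{proof}

\subsection{Reduction to a ring}\label{sec:ring}

It is convenient to have finitely many sites. Let $S_x$ be the generator that exchanges $\eta_x$ and $\eta_{x+1}$ at rate one, so that $S_x^*1=0$. For large $k$, consider on the ring $\zz/4k\zz$ the operator
\[
\cL^\circ+\sum_{|x|\le k}V_x+C_0\sum_{||x|-k|\le r}S_x=\sum_{|x|\le k}\cL_x+\sum_{|x|>k}\cL^\circ_x-G_k+G_{-k-1}+C_0\sum_{||x|-k|\le r}S_x .
\]
If $C_0$ is a large constant, this is a Markov generator with bounded rates, in which forward jumps have rate at least $\mfa$. It agrees with $\cL$ on $[-k/2,k/2]$.

The rates are bounded and of finite range. So, as $k\to\infty$, the ring process can be coupled with the process on $\zz$ so that they agree on any fixed space-time window with probability tending to one. Moreover, $\sup_{s\le t}|h_s(x)|-|x|$ is dominated by a Poisson variable of mean $Ct$. Therefore the laws of the variables $h_t(x)$ and the quantities $\Lambda(X)$ converge as $k\to\infty$. It is enough to prove our estimates on the ring, with constants that do not depend on $k$.

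In Sections \ref{sec:energy} and \ref{sec:super} we work on the ring. We write $\cL$ for the ring generator and absorb the terms $C_0S_x$ into the $V_x$. Then
\begin{equation}\label{eqn:decomp}
\cL-\cL^\circ=\sum_xV_x,\qquad V_x^*1=0 .
\end{equation}
Each $V_x$ has bounded rates, involves only the sites of $I_x$, and \emph{can have negative rates only on forward jumps}.

Let $\Omega$ be the countable set of height functions with $4k$-periodic increments, with no constraint on $h(0)$. Give $h\in\Omega$ the weight $\pi(h):=\nu_\rho(\eta)$, where $\eta$ is the configuration of $h$ on the ring. Then
\begin{equation}\label{eqn:level}
\pi\{h:h(x)=j\}=1\qquad\text{for all }x,j\in\zz .
\end{equation}
The weight $\pi$ is unchanged by jumps. It is invariant for $\cL^\circ$, and by \eqref{eqn:decomp} also for $\cL$.

A \emph{cluster at $x$} is the set $\cC\subset\Omega$ of height functions obtained from a given one by rearranging the particles inside $I_x$. A cluster has bounded size, it is connected by forward jumps if we ignore their orientation, and $\pi$ is constant on it. By \eqref{eqn:decomp}, for every function $U$,
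\begin{equation}\label{eqn:cancel}
\sum_{h,h'\in\cC}V_x(h,h')\big(U(h')-U(h)\big)=0 .
\end{equation}

\section{The weighted energy estimate}\label{sec:energy}

\subsection{Statement and proof}

We treat two cases. Here $K_0\ge2$ is a large constant and $p$ is a large integer.
\begin{enumerate}[label=(\alph*)]
\item $\cA=\cL$, $\cB=\cL^\circ$ and $K=K_0$.
\item $\cA=\cL^{(j)}$, $\cB=\cL^{(j+1)}$ and $K=2$, where $\cL^{(j)}:=\cL^\circ+\frac jp(\cL-\cL^\circ)$ and $0\le j<p$.
\end{enumerate}
In both cases, $\cA$ and $\cB$ are Markov generators that preserve $\pi$, and their forward jumps have rate at least $\mfa$. Let $f_s\ge0$ and $\varphi_s>0$ be functions on $\Omega$, continuously differentiable in $s$, with
\[
\partial_sf_s=\cA^*f_s,\qquad\partial_s\varphi_s+\cB\varphi_s\le0 .
\]
Define
\[
\Phi(s):=\sum_h\pi(h)f_s(h)^2\varphi_s(h)^{1/K}.
\]
The sum is understood in one of two ways.
\begin{enumerate}[label=(S\arabic*)]
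\item The function $f_0$ has finite support, and $\varphi$, $1/\varphi$ and $\partial_s\varphi$ are bounded. We sum over all of $\Omega$.
\item The shift $h\mapsto h+1$ multiplies each of $f$ and $\varphi$ by a constant, and leaves $f^2\varphi^{1/K}$ unchanged. All sums over states, jumps and clusters are taken modulo this shift, and are finite.
\end{enumerate}

\begin{prop}\label{prop:energy}
The constants $K_0$ and $p$ can be chosen so that the following holds. In case {\rm(a)}, assume that $|\log\varphi_s(h')-\log\varphi_s(h)|\le1$ for every forward jump $h\to h'$. In case {\rm(b)}, assume nothing further. Then $\Phi$ is non-increasing.
\end{prop}

\begin{proof}
Let $U=\varphi^{1/K}$, and let $\alpha$ and $\beta$ be the rates of $\cA$ and $\cB$. For a jump $h\to h'$, we write $f,U$ for the values at $h$ and $f',U'$ for the values at $h'$. We set $z=\log(\varphi(h')/\varphi(h))$.

\emph{Step 1: the derivative of $\Phi$.} Invariance of $\pi$ means that at each state the total rate in equals the total rate out. Hence $\cA^*f(h')=\sum_h\alpha(h,h')(f(h)-f(h'))$, and $\sum\pi\alpha\,U'f'^2=\sum\pi\alpha\,Uf^2$, where the sums are over jumps. Using $2f'(f-f')=f^2-f'^2-(f-f')^2$, we find
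\[
\sum_h\pi\,2Uf\,\partial_sf=\sum_{h\to h'}\pi\alpha\big[f^2(U'-U)-U'(f-f')^2\big].
\]
The quantity $K(\e^{z/K}-1)$ is non-increasing in $K$. So for $K\ge2$ we have $\e^z-1\ge K(\e^{z/K}-1)+(\e^{z/2}-1)^2$. Therefore
\[
\partial_sU\le-\frac UK\sum_{h'}\beta\,(\e^z-1)\le-\sum_{h'}\beta\Big[(U'-U)+\frac UK(\e^{z/2}-1)^2\Big].
\]
Combining the two displays,
\[
\Phi'\le\sum_{h\to h'}\pi\Big[(\alpha-\beta)f^2(U'-U)-\alpha\,U'(f-f')^2-\frac\beta Kf^2U(\e^{z/2}-1)^2\Big].
\]
For a cluster $\cC$ at $x$, define
\[
T:=\sum V_x(h,h')f^2(U'-U),\qquad\cD:=\sum_{\rm forward}U'(f-f')^2,\qquad\cG:=\sum_{\rm forward}f^2U(\e^{z/2}-1)^2 .
\]
The first sum is over all jumps inside $\cC$, and the other two are over the forward jumps inside $\cC$. Each forward jump lies in at most $2r$ clusters. By \eqref{eqn:decomp}, it is enough to show that in every cluster, with $c_0=\mfa/(2r)$,
\begin{equation}\label{eqn:goal}
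T\le c_0\Big(\cD+\frac{\cG}{K_0}\Big)\quad\text{in case (a)},\qquad-\frac Tp\le c_0\Big(\cD+\frac\cG2\Big)\quad\text{in case (b)}.
\end{equation}
By \eqref{eqn:cancel}, we may subtract a constant from $f^2$ in the definition of $T$. Writing $\osc$ for the oscillation over $\cC$, we get
\begin{equation}\label{eqn:osc}
|T|\le C\osc(f^2)\osc(U).
\end{equation}

\emph{Step 2: case (a).} Let $z_*\le1$ be the maximum of $|z|$ over the forward jumps in $\cC$. Let $f_*$ and $U_*$ be the values of $f$ and $U$ at the starting point of a jump that attains it. If $K_0$ is large, all values of $U$ on $\cC$ lie between $U_*/2$ and $2U_*$. Since $\cC$ is connected and has bounded size,
\[
\osc(U)\le\frac{CU_*z_*}{K_0},\qquad U_*\osc(f)^2\le C\cD,\qquad f_*^2U_*z_*^2\le C\cG .
\]
Also $\osc(f^2)\le2\osc(f)(f_*+\osc(f))$. Then \eqref{eqn:osc} gives
\[
|T|\le\frac C{K_0}\big(\sqrt{\cD\cG}+\cD\big)\le\frac{c_0}{K_0}\cG+\frac{C'}{K_0}\cD .
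\]
This proves \eqref{eqn:goal} for $K_0$ large.

\emph{Step 3: case (b).} Now $\e^{z/2}=U'/U$, so $\cG=\sum f^2(U'-U)^2/U$. Let $\mu$ be the maximum of $f^2U$ over $\cC$, attained at $h_*$. We may assume that $\mu>0$. Put $\gamma:=((\cD+\cG)/\mu)^{1/2}$, and let $\gamma_0$ be a small constant.

Suppose first that $\gamma\le\gamma_0$. We claim that
\begin{equation}\label{eqn:flat}
f(h)=f(h_*)(1+O(\gamma)),\qquad U(h)=U(h_*)(1+O(\gamma))\qquad\text{for all }h\in\cC .
\end{equation}
Consider a forward jump $h\to h'$ in $\cC$.
\begin{itemize}
\item If $f^2U\ge\mu/2$, the term of this jump in $\cG$ gives $U'/U=1+O(\gamma)$. Its term in $\cD$ then gives $f'/f=1+O(\gamma)$.
\item If $f'^2U'\ge\mu/2$, its term in $\cD$ gives $f/f'=1+O(\gamma)$. Its term in $\cG$ then gives $(U'-U)^2/(UU')\le C\gamma^2$, so that $U/U'=1+O(\gamma)$.
\end{itemize}
Every state of $\cC$ is reached from $h_*$ by a bounded number of forward jumps, taken in either direction. If $\gamma_0$ is small, the bound $f^2U\ge\mu/2$ persists along the way, and \eqref{eqn:flat} follows by induction. By \eqref{eqn:osc}, $|T|\le C\mu\gamma^2=C(\cD+\cG)$.

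Suppose next that $\gamma>\gamma_0$. On a forward jump we have $f^2|U'-U|\le f^2U+f^2(U'-U)^2/U\le\mu+\cG$. On any other jump we have $V_x(h,h')\ge0$, so that $-V_x(h,h')f^2(U'-U)\le Cf^2U\le C\mu$. Hence
\[
-T\le C(\mu+\cG)\le C\gamma_0^{-2}(\cD+\cG).
\]
In both situations $-T\le C(\cD+\cG)$, with $C$ independent of $p$. This proves \eqref{eqn:goal} for $p$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compare}}

We recall the graphical construction of the TASEP. Each $x$ carries a Poisson clock of rate one, and when it rings we update
\begin{equation}\label{eqn:update}
h(x)\leftarrow\max\{h(x-1),\,h(x+1)-1\}.
\end{equation}
Under common clocks, this rule preserves the order of height functions, and it commutes with adding constants and with taking maxima. Adding a ring can only lower the heights.

Add to $X$ the term $-(\sum_i\lambda_i)h_0(0)$. This does not change $X$ when $h_0(0)=0$, and it makes $X$ invariant under vertical shifts. Write $X=X_{\le s}+X_{>s}$ according to the times of the terms. With $\cA,\cB,K$ as in either case above, define
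\[
f_s(h):=\ee^{\cA}\big[\e^{X_{\le s}/(2K)}\,\big|\,h_s=h\big],\qquad\varphi_s(h):=\ee^{\cB}\big[\e^{X_{>s}}\,\big|\,h_s=h\big].
\]
In the first formula the process is started from the invariant measure $\pi$, so that its past evolves from $h$ according to $\cA^*$.

Between the times $t_i$, these functions solve $\partial_sf=\cA^*f$ and $\partial_s\varphi+\cB\varphi=0$, and they satisfy (S2). At time $t_i$, the function $f$ gains the factor $\e^{\lambda_ih(x_i)/(2K)}$ and $\varphi$ loses the factor $\e^{\lambda_ih(x_i)}$. So $\Phi$ is continuous. In case (a), let $h\to h'$ be a forward jump. Then $h-1\le h'\le h$, and the TASEP preserves these inequalities. Hence $|\log\varphi_s(h')-\log\varphi_s(h)|\le\sum_i|\lambda_i|$, which we assume to be at most $1$ in this case.

Let $t=\max_it_i$. By Jensen's inequality, Proposition \ref{prop:energy}, and Jensen's inequality again,
\[
\ee^\cA_\rho\big[\e^{X/(2K)}\big]^2\le\ee^{\cA}_\rho\Big[\ee_\rho^\cA\big[\e^{X/(2K)}\,\big|\,\eta_t\big]^2\Big]=\Phi(t)\le\Phi(0)=\ee_\rho^{\cB}\Big[\ee^\cB_\rho\big[\e^X\,\big|\,\eta_0\big]^{1/K}\Big]\le\ee^\cB_\rho\big[\e^X\big]^{1/K}.
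\]
That is, $2K\Lambda^\cA(X/(2K))\le\Lambda^\cB(X)$. Case (a) gives \eqref{eqn:comp-a} with the constant $2K_0$. Applying case (b) for $j=0,\dots,p-1$ gives \eqref{eqn:comp-b} with the constant $4^p$. By convexity, the left sides of \eqref{eqn:comp-a} and \eqref{eqn:comp-b} are non-increasing in $K_*$, so we may take $K_*=\max\{2K_0,4^p\}$. \qed

\section{Upper bound for the lower tail}\label{sec:lower}

\subsection{A supersolution built from disjoint paths}\label{sec:super}

Order $\zz^2$ coordinatewise. To a height function $h$ associate the set of cells
\[
D(h):=\{(i,j)\in\zz^2:h(i-j)>-j\}.
\]
Since $h$ has increments in $\{0,1\}$, this set is closed under increasing $i$ or $j$. A forward jump across a bond removes a minimal element of $D(h)$.

Fix a rectangle $\Delta=[1,M]\times[1,N]$ and an integer $n\ge1$. We take the ring so large that a forward jump removes at most one cell of $\Delta$. Give the cells $a\in\Delta$ independent exponential weights $\omega_a$ of mean one. These weights are auxiliary, and are independent of the particle system. Let $G^{(n)}(h)$ be the largest total weight of a union of $n$ chains in $D(h)\cap\Delta$. Write $G^{(n)}_{M,N}$ for the same quantity with $D(h)\cap\Delta$ replaced by $\Delta$, so that $G^{(1)}_{M,N}$ is the usual last passage time. For $0<\lambda\le1$, set
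\[
\psi(h):=\ee\big[\e^{-\lambda G^{(n)}(h)}\big].
\]
Since $D(h)$ is closed upwards,
\begin{equation}\label{eqn:psi-ends}
\psi(h)=\ee\big[\e^{-\lambda G^{(n)}_{M,N}}\big]\ \text{ if }h(0)\ge0,\qquad\psi(h)=1\ \text{ if }h(M-N)\le-N .
\end{equation}

\begin{lem}\label{lem:super}
For every forward jump $h\to h'$ we have $\psi(h)\le\psi(h')\le(1+\lambda)\psi(h)$. Moreover, $\cL^\circ\psi\le\lambda n\psi$.
\end{lem}

\begin{proof}
Only jumps that remove a cell $a\in\Delta$ change $\psi$. Removing $a$ has the same effect on $G^{(n)}$ as setting $\omega_a=0$. For a Lipschitz function $F$, integration by parts gives $\ee[F(\omega_a)]-F(0)=\ee[F'(\omega_a)]$. The optimal set $\Gamma$ in the definition of $G^{(n)}(h)$ is almost surely unique, and $\partial_{\omega_a}G^{(n)}(h)=\mathbf 1\{a\in\Gamma\}$. Therefore
\[
\psi(h')-\psi(h)=\lambda\,\ee\big[\e^{-\lambda G^{(n)}(h)}\mathbf 1\{a\in\Gamma\}\big].
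\]
This proves the first claim. The cells that can be removed from $D(h)$ form an antichain, and $\Gamma$ contains at most $n$ elements of an antichain. Summing over $a$ proves the second claim.
\end{proof}

The next lemma fixes the parameters. Its proof is in Appendix \ref{a:wishart}.

\begin{lem}\label{lem:wishart}
Let $\theta\in(0,1)$. There are $c,C>0$, depending only on $\theta$, such that the following holds. Let $|x|\le(1-\theta)t$ and $Ct^{1/3}\le s\le t$, and set
\[
N=\lfloor-g(t,x)+s/2\rfloor,\qquad M=N+x .
\]
Then there are $n\ge1$ and $\lambda\in(0,1]$ with
\[
\e^{\lambda nt}\,\ee\big[\e^{-\lambda G^{(n)}_{M,N}}\big]\le\e^{-cs^3/t}.
\]
\end{lem}

\begin{prop}\label{prop:window}
Let $x,t,s$ be as in Lemma \ref{lem:wishart}, let $g=g(t,x)$, and let $s'\ge s$. Then, for all $\rho\in(0,1)$,
\[
\pp_\rho\big[g-s'<h_t(x)\le g-s\big]\le2(s'/s)^{1/2}\e^{-cs^3/t}.
\]
\end{prop}

\begin{proof}
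Take $M,N,n,\lambda$ from Lemma \ref{lem:wishart}. We apply case (a) of Proposition \ref{prop:energy}, under (S1), to
\[
f_0(h)=\mathbf 1\{0\le h(0)\le s/2\},\qquad\varphi_\tau(h)=\e^{\lambda n(t-\tau)}\psi(h),\qquad0\le\tau\le t .
\]
The hypotheses on $\varphi$ hold by Lemma \ref{lem:super}. Let $q\ge s/2$ be the number of integers in $[0,s/2]$. By \eqref{eqn:level}, \eqref{eqn:psi-ends} and Lemma \ref{lem:wishart},
\[
\Phi(t)\le\Phi(0)\le q\,\e^{-cs^3/(K_0t)}.
\]
The measure $q^{-1}f_t\pi$ is the law of $h_t+j$, where $h_t$ has law $\pp_\rho$ and $j$ is an independent uniform integer in $[0,s/2]$. Let $P$ be the probability in the statement, and let
\[
E:=\{h\in\Omega:g-s'<h(x)\le g-s/2\}.
\]
Then $qP\le\sum_{h\in E}\pi f_t$. Since $g-s/2\le-N$, we have $\varphi_t=1$ on $E$ by \eqref{eqn:psi-ends}. Also $\pi(E)\le2s'$ by \eqref{eqn:level}. The Cauchy--Schwarz inequality gives
\[
qP\le\pi(E)^{1/2}\,\Phi(t)^{1/2}\le(2s'q)^{1/2}\e^{-cs^3/(2K_0t)} .
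\]
This is the claim on the ring. It passes to $\zz$ as explained in Section \ref{sec:ring}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

We begin with very large $s$. Let $s\ge C_1t$, where $C_1\ge8$, and suppose that $h_t(x)\le g-s\le-s$. Height functions are $1$-Lipschitz. So for every $|y|\le s/4$ we have $h_t(y)\le-5s/8$ and $h_0(y)\ge-s/4$. Each jump changes at most $r$ heights, each by one. Hence at least $cs^2$ jumps have crossed these bonds by time $t$. The number of such jumps is dominated by a Poisson variable of mean $Cst$. If $C_1$ is large, we conclude that
\begin{equation}\label{eqn:poisson}
\pp_\rho[h_t(x)\le g-s]\le\e^{-cs^2},\qquad s\ge C_1t .
\end{equation}

Now let $Ct^{1/3}\le s\le t$. Cover $[s,C_1t)$ by the intervals $[s,2s),[2s,4s),\dots$, followed by a last interval $[2^js,C_1t)$, where $t/2<2^js\le t$. The ratio of the endpoints of each interval is bounded. By Proposition \ref{prop:window} and \eqref{eqn:poisson},
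\[
\pp_\rho[h_t(x)\le g-s]\le C\sum_{i\ge0}\e^{-c\,8^is^3/t}+\e^{-ct^2}\le C\e^{-cs^3/t}.
\]
For $t\le s\le C_1t$ we use the bound at $s=t$. For $s\le Ct^{1/3}$ the claim is trivial after increasing $C$. This proves \eqref{eqn:lower}.

Finally, let $\eta$ be a deterministic initial configuration, and let $R=\lceil\varepsilon s^3/t\rceil$ with $\varepsilon>0$ small. Let $\eta'$ have the law $\nu_{1/2}$ conditioned to agree with $\eta$ on $[-R,R]$. Run the two processes with the same graphical construction. They can give different values to $h_t(x)$ only if a chain of at least $c(R-t)$ successive clock rings links the complement of $[-R,R]$ to a neighborhood of $x$. If $R\ge Ct$, this has probability at most $\e^{-cR}$. By \eqref{eqn:lower},
\[
\pp_\eta[h_t(x)\le g-s]\le2^{2R+1}C\e^{-cs^3/t}+\e^{-cR}.
\]
We choose $\varepsilon$ so that the first term is at most $C\e^{-cs^3/(2t)}$. The condition $R\ge Ct$ then holds for $s\ge C't^{2/3}$. \qed

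\section{Matching bounds}\label{sec:main}

In this section we fix $\rho$ and $A$, assume that $|x-vt|\le At^{2/3}$, and write
\[
Y:=h_t(x)-m(t,x).
\]
We may assume that $t$ is large, since otherwise the range of $u$ in Theorem \ref{thm:main} is empty for small $c$. We use two known estimates. The first is the upper tail of the stationary TASEP. It is the totally asymmetric case of the theorem of \cite{LS} on the ASEP current; see also \cite{EJS}. It states that
\begin{equation}\label{eqn:tasep-up}
c\,\e^{-Cs^{3/2}t^{-1/2}}\le\pp_\rho^\circ[Y\ge s]\le C\e^{-cs^{3/2}t^{-1/2}},\qquad t^{1/3}\le s\le ct .
\end{equation}
The second is the lower bound of Basu, Ganguly, Hegde and Krishnapur \cite{BGHK} for the largest Wishart eigenvalue, which has the law of $G^{(1)}_{M,N}$ by \cite{Joh}. If $M/N$ is bounded above and below, then
\begin{equation}\label{eqn:bghk}
\pp\big[G^{(1)}_{M,N}\le(\sqrt M+\sqrt N)^2-s\big]\ge c\,\e^{-Cs^3/N},\qquad0<s\le cN .
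\end{equation}

\subsection{Lower bound for the lower tail of the TASEP}

We first transfer \eqref{eqn:bghk} from step data to stationary data.

\begin{prop}\label{prop:tasep-low}
For $Ct^{1/3}\le s\le ct$ we have $\pp^\circ_\rho[Y\le-s/2]\ge c\,\e^{-Cs^3/t}$.
\end{prop}

\begin{proof}
Extend the clocks to negative times. Let $d(y,t';x,t)$ be the height at $(x,t)$ of the TASEP started at time $t'$ from the step profile $\min\{\cdot-y,0\}$. The usual correspondence with LPP \cite{Joh} reads
\begin{equation}\label{eqn:lpp}
\pp[d(0,0;x,t)\le-N]=\pp\big[G^{(1)}_{N+x,N}\le t\big].
\end{equation}
Since $G^{(n)}_{M,N}\le nG^{(1)}_{M,N}$, Markov's inequality shows that for $x,t,s$ in the range of Lemma \ref{lem:wishart},
\begin{equation}\label{eqn:step-up}
\pp[d(0,0;x,t)\le g(t,x)-s]\le\e^{-cs^3/t}.
\end{equation}
Set $\bar d(y,t';x,t)=d(y,t';x,t)-m(t-t',x-y)$ and $\bar h_0(y)=h_0(y)-\rho y$. Every height function is the maximum of the translated step profiles that lie below it. By \eqref{eqn:update} and the linearity of $m$,
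\begin{equation}\label{eqn:var}
Y=\max_y\big[\bar h_0(y)+\bar d(y,0;x,t)\big],\qquad\bar d(y_0,-\tau;x,t)\ge\bar d(y_0,-\tau;y,0)+\bar d(y,0;x,t).
\end{equation}

\emph{Step 1: an interval of starting points.} Let $\tau=\kappa t$, where $\kappa\in(0,1)$ will be chosen small. The constants in the range of $s$ are chosen after $\kappa$. Let $y_0=\lfloor-v\tau\rfloor$ and $w=\lfloor(s\tau)^{1/2}\rfloor$. We claim that the event
\[
E_1:=\Big\{\max_{|y|\le w}\bar d(y,0;x,t)\le-s\Big\}
\]
has probability at least $c\,\e^{-Cs^3/t}$.

Take $N=\lceil-g(t+\tau,x-y_0)+3s\rceil$ and $M=N+x-y_0$. Then $(\sqrt M+\sqrt N)^2\le t+\tau+Cs$. Since $m\ge g$, the bounds \eqref{eqn:lpp} and \eqref{eqn:bghk} give
\[
\pp[\bar d(y_0,-\tau;x,t)\le-3s]\ge c_1\e^{-C_1s^3/t},
\]
with $c_1$ and $C_1$ independent of $\kappa$. For $|y|\le w$ we have $(y-y_0-v\tau)^2/(4\tau)\le s$. So by \eqref{eqn:parabola}, and by \eqref{eqn:step-up} with $\theta=\min\{\rho,1-\rho\}$,
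\[
\pp[\bar d(y_0,-\tau;y,0)\le-2s]\le\e^{-c_2s^3/(\kappa t)},
\]
with $c_2$ independent of $\kappa$. The leftmost maximizer $y_*$ in the definition of $E_1$ is independent of the clocks at negative times. Hence the last bound also holds with $y_*$ in place of $y$. If $\bar d(y_0,-\tau;x,t)\le-3s$, then by \eqref{eqn:var} either $E_1$ occurs or $\bar d(y_0,-\tau;y_*,0)\le-2s$. Therefore
\[
\pp[E_1]\ge c_1\e^{-C_1s^3/t}-\e^{-c_2s^3/(\kappa t)}.
\]
The claim follows by fixing $\kappa\le c_2/(2C_1)$ and taking $s^3/t$ large.

\emph{Step 2: tilting the initial data.} Let $\varepsilon=4s/w$, which is small since $s\le ct$. Let $\tilde\nu$ be the product measure with density $\rho+\varepsilon$ on $[-w+1,0]$, density $\rho-\varepsilon$ on $[1,w]$, and density $\rho$ elsewhere. Couple it with $\nu_\rho$ monotonically, independently at each site. Let $\tilde h_0$ and $h_0$ be the two initial heights, and let $\tilde Y$ and $Y$ be the resulting values of $h_t(x)-m(t,x)$ under common clocks. Then $\tilde h_0\le h_0$. On each of the half-lines $y\ge w$ and $y\le-w$, the difference $h_0(y)-\tilde h_0(y)$ is equal to a single binomial variable of mean $4s$.

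With probability at least $\frac12$, the initial data satisfy
\[
h_0(y)-\tilde h_0(y)\ge2s\ \text{ for all }|y|\ge w,\qquad\max_{|y|\le w}\bar h_0(y)\le\frac s2,\qquad\pp^\circ_\rho[Y\le s\mid h_0]\ge\frac12 .
\]
Indeed, each condition has probability close to one when $s^3/t$ is large. For the first this follows from Chebyshev's inequality. For the second it follows from Kolmogorov's inequality, since $w/s^2\le(t/s^3)^{1/2}$. For the third it follows from \eqref{eqn:tasep-up} and Markov's inequality.

Fix such initial data. The events $E_1$ and $\{Y\le s\}$ are both increasing in the clocks. By the Harris--FKG inequality, their intersection has probability at least $\pp[E_1]/2$. On this intersection, \eqref{eqn:var} gives $\tilde Y\le-s/2$: the terms with $|y|\le w$ are at most $s/2-s$, and the others are at most $Y-2s\le-s$. Thus $\pp[\tilde Y\le-s/2]\ge c\,\e^{-Cs^3/t}$.

Finally, by the Cauchy--Schwarz inequality,
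\[
\pp[\tilde Y\le-s/2]^2\le\pp_\rho^\circ[Y\le-s/2]\;\nu_\rho\Big[\Big(\frac{\mathrm d\tilde\nu}{\mathrm d\nu_\rho}\Big)^2\Big]=\pp_\rho^\circ[Y\le-s/2]\Big(1+\frac{\varepsilon^2}{\rho(1-\rho)}\Big)^{2w}.
\]
Since $\varepsilon^2w\le C(s^3/t)^{1/2}\le Cs^3/t$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Write $F(\lambda)=\log\ee_\rho[\e^{\lambda Y}]$ and $F^\circ(\lambda)=\log\ee^\circ_\rho[\e^{\lambda Y}]$. Both are nonnegative, since $Y$ is centered. By Theorem \ref{thm:compare},
\begin{equation}\label{eqn:F}
F(\lambda)\le K_*^{-1}F^\circ(K_*\lambda)\ \text{ for }|\lambda|\le K_*^{-1},\qquad F(\lambda)\ge K_*F^\circ(\lambda/K_*)\ \text{ for all }\lambda .
\end{equation}
The Paley--Zygmund inequality gives, for all real $\lambda$,
\begin{equation}\label{eqn:pz}
\pp_\rho\big[\lambda Y\ge F(\lambda)-\log2\big]\ge\tfrac14\,\e^{2F(\lambda)-F(2\lambda)}\ge\tfrac14\,\e^{-F(2\lambda)}.
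\end{equation}

\emph{The upper tail.} Heights can only decrease in the TASEP, so $Y\le Ct$ under $\pp^\circ_\rho$. Integrating the upper bound in \eqref{eqn:tasep-up} then gives $F^\circ(\lambda)\le C+C\lambda^3t$ for $0\le\lambda\le c$. The lower bound in \eqref{eqn:tasep-up}, with $s$ a small multiple of $\lambda^2t$, gives $F^\circ(\lambda)\ge c\lambda^3t-C$ in the same range. (If this $s$ is less than $t^{1/3}$, we use $F^\circ\ge0$ instead.) By \eqref{eqn:F},
\[
c\lambda^3t-C\le F(\lambda)\le C\lambda^3t+C,\qquad0\le\lambda\le c .
\]
Markov's inequality, with $\lambda$ a small multiple of $u^{1/2}t^{-1/3}$, gives the upper bound in \eqref{eqn:main-up}. If instead $\lambda$ is a large multiple of $u^{1/2}t^{-1/3}$, then $F(\lambda)-\log2\ge\lambda ut^{1/3}$ and $F(2\lambda)\le Cu^{3/2}$. So \eqref{eqn:pz} gives the lower bound in \eqref{eqn:main-up}.

\emph{The lower tail.} By \eqref{eqn:parabola}, $0\le m(t,x)-g(t,x)\le A^2t^{1/3}/4$. Hence \eqref{eqn:lower} gives
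\[
\pp_\rho[Y\le-s]\le C\exp\big(-c\min\{s^3/t,s^2\}\big),\qquad s\ge0 .
\]
This contains the upper bound in \eqref{eqn:main-low}. Integrating it, we get $F(-\lambda)\le C+C\lambda^{3/2}t^{1/2}$ for $0\le\lambda\le t$. Proposition \ref{prop:tasep-low}, with $s$ a small multiple of $(\lambda t)^{1/2}$, gives $F^\circ(-\lambda)\ge c\lambda^{3/2}t^{1/2}-C$ for $0\le\lambda\le t$. The second inequality in \eqref{eqn:F} holds for all $\lambda$, so
\[
c\lambda^{3/2}t^{1/2}-C\le F(-\lambda)\le C\lambda^{3/2}t^{1/2}+C,\qquad0\le\lambda\le t .
\]
Let $\lambda$ be a large multiple of $u^2t^{-1/3}$. For $u\le ct^{2/3}$ we have $2\lambda\le t$. Then $F(-\lambda)-\log2\ge\lambda ut^{1/3}$ and $F(-2\lambda)\le Cu^3$. Applying \eqref{eqn:pz} at $-\lambda$ gives the lower bound in \eqref{eqn:main-low}. \qed

\appendix
\section{Proof of Lemma \ref{lem:wishart}}\label{a:wishart}

We adapt the test vector argument of Ledoux and Rider \cite{LR}, using $n$ vectors with disjoint supports in place of one. Constants depend only on $\theta$.

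Both $M$ and $N$ are of order $t$. Let $S=\sqrt M+\sqrt N$. If $N$ and $M$ were equal to $(t-x)^2/(4t)$ and $(t+x)^2/(4t)$, we would have $S^2=t$. Each exceeds this value by at least $s/2-1$. Hence
\begin{equation}\label{eqn:S}
t+c_0s\le S^2\le Ct
\end{equation}
for some $c_0>0$. By symmetry we may assume that $M\ge N$.

We use two classical facts. First, by Greene's theorem \cite{Gre} and the RSK correspondence \cite{Joh,DW}, $G^{(n)}_{M,N}$ has the law of $\sigma_1^2+\dots+\sigma_n^2$. Here $\sigma_1\ge\sigma_2\ge\cdots$ are the singular values of an $M\times N$ matrix of independent standard complex Gaussians. Second, by \cite{DE}, these have the law of the singular values of an $N\times N$ bidiagonal matrix $B$ with independent nonnegative entries satisfying
\[
B_{i,i}^2\sim\mathrm{Gamma}(M-i+1),\qquad B_{i+1,i}^2\sim\mathrm{Gamma}(N-i).
\]
If $Z\ge0$ and $Z^2\sim\mathrm{Gamma}(k)$, then $\ee[Z]\ge\sqrt{k-1}$. Also, $Z$ is the norm of a Gaussian vector whose coordinates are independent with variance $\frac12$. By Gaussian concentration, $\ee[\e^{a(Z-\ee Z)}]\le\e^{a^2/4}$ for all real $a$.

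Let $\ell\ge1$ be an integer with $n\ell\le N/2$. Let $e_1$ be the unit vector with entries $\sqrt{2/(\ell+1)}\,\sin(\pi i/(\ell+1))$ for $1\le i\le\ell$, and zero otherwise. Its entries are at most $\sqrt{2/\ell}$, and $\sum_ie_1(i)e_1(i+1)=\cos(\pi/(\ell+1))$. Let $e_j$ be $e_1$ translated by $(j-1)\ell$. The vectors $e_1,\dots,e_n$ are orthonormal, so Ky Fan's inequality gives
\[
\Sigma:=\sum_{j=1}^n\langle e_j,Be_j\rangle\le\sigma_1+\dots+\sigma_n .
\]
The variable $\Sigma$ is a linear combination of the entries in the first $n\ell$ rows of $B$. Its coefficients are nonnegative, and their squares sum to at most $Cn/\ell$. Therefore
\[
\ee[\Sigma]\ge n\Big(S-\frac{Cn\ell}{\sqrt t}-\frac{C\sqrt t}{\ell^2}\Big),\qquad\ee\big[\e^{a(\Sigma-\ee\Sigma)}\big]\le\e^{Ca^2n/\ell}.
\]
Since $\sigma^2\ge2S\sigma-S^2$, we have $\sigma_1^2+\dots+\sigma_n^2\ge2S\Sigma-nS^2$. Taking $a=-2\lambda S$ and using \eqref{eqn:S}, we obtain
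\[
\log\Big(\e^{\lambda nt}\,\ee\big[\e^{-\lambda G^{(n)}_{M,N}}\big]\Big)\le-\lambda n\Big(c_0s-Cn\ell-\frac{Ct}{\ell^2}-\frac{C\lambda t}{\ell}\Big).
\]
Now choose
\[
\ell=\big\lceil C_1(t/s)^{1/2}\big\rceil,\qquad n=\lfloor c_1s/\ell\rfloor,\qquad\lambda=c_2s\ell/t,
\]
first taking $C_1$ large, and then $c_1$ and $c_2$ small. Since $s\le t$, we have $n\ell\le N/2$ and $\lambda\le1$, and the last bracket is at least $c_0s/2$. If $s\ge Ct^{1/3}$ with $C$ large, then $n\ge c_1s/(2\ell)\ge1$. Hence $\lambda ns\ge c_1c_2s^3/(2t)$, which proves the lemma. \qed

\end{document}
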